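\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Instanton singularities without monodromy]
{Non-removable singularities of instantons without monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the removal of singularities and the quantization of charge fail
for finite energy instantons across sets of capacity zero with locally simply
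connected complement. Every positive real charge occurs, over every closed
oriented $4$-manifold. The singular sets have finite $2$-dimensional Hausdorff
measure, and this is optimal.
\end{abstract}

\maketitle

\section{Introduction}

This paper asks how small the singular set of a finite energy ASD connection
can be when neither potential theory nor the fundamental group can detect it.

We begin with notation. Throughout, $X$ is a closed connected oriented
Riemannian $4$-manifold and $\Hm^2$ is the $2$-dimensional Hausdorff measure.
We regard $SU(2)$ as the unit quaternions and give $su(2)$ the orthonormal basis
$i,j,k$. An \emph{instanton} over an open subset of $X$ is an ASD connection $A$
on an $SU(2)$-bundle with $F_A\in L^2$. Its \emph{charge} is
\[ \kappa(A):=\frac{1}{8\pi^2}\int \mathrm{tr}(F_A\wedge F_A)
   =\frac{1}{4\pi^2}\int|F_A|^2 .\]
If $A$ and its bundle extend smoothly over $X$, then $\kappa(A)$ is an integer.
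Here is our main theorem.

\begin{theorem}\label{main}
Let $\kappa$ and $\varepsilon$ be positive real numbers. Every nonempty open
subset of $X$ contains a compact set $K$ with the following properties.
\begin{enumerate}
\item $\Hm^2(K)\le\varepsilon$. In particular $K$ has capacity zero.
\item For every connected open set $V\subset X$, the set $V\setminus K$ is
connected and $\pi_1(V\setminus K)\to\pi_1(V)$ is an isomorphism.
\item There is a smooth instanton $A$ over $X\setminus K$ with
$\kappa(A)=\kappa$.
\end{enumerate}
If $\kappa\notin\Z$, the singularity of $A$ along $K$ is not removable.
\end{theorem}

Capacity zero means that there are smooth functions $0\le\chi_n\le 1$ which
vanish near $K$ and tend to $1$ in $W^{1,2}$. It follows from
$\Hm^2(K)<\infty$; see \cite[Section 4.7]{EG}. The next statement shows that
(1) cannot be improved to $\Hm^2(K)=0$.

\begin{theorem}\label{removable}
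If $K\subset X$ is compact and $\Hm^2(K)=0$, then every smooth finite energy
$SU(2)$ Yang--Mills connection over $X\setminus K$ extends smoothly over $X$,
together with its bundle.
\end{theorem}

Theorem \ref{main} has no abelian or flat counterpart.

\begin{example}
The usual reason for a set of finite area to be non-removable is monodromy.
The model is the flat connection $i\alpha\,d\theta$, $\alpha\notin\Z$, on the
complement of a plane in $\R^4$. Now let $K$ satisfy (1) and (2). By (2), every
flat connection on $X\setminus K$, with any structure group, extends over $X$.
So does every finite energy $U(1)$ Yang--Mills connection. Indeed, the
functions $\chi_n$ show that its curvature is closed and coclosed across $K$,
hence smooth. Subtracting a local primitive then leaves a flat connection.
\end{example}

Our starting point is the analogy between instantons and meromorphic functions.
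Tsukamoto \cite{Tsukamoto} found the sharp curvature gap for ASD connections
over the cylinder $\R\times S^3$, that is, over $S^4$ with two points deleted.
It corresponds to Lehto's theorem \cite{Lehto} on isolated singularities.
After isolated singularities, function theory turns to Painlev\'e's problem of
removing compact sets. Sets of logarithmic capacity zero are removable for
meromorphic functions of finite spherical area. Theorem \ref{main} shows that
the analogy breaks down here, even when monodromy is excluded. For instance,
the cylinder has simply connected open subsets, with compact complement of
capacity zero, which carry non-flat instantons of arbitrarily small energy.
(We assert that the curvature is in $L^2$, not that it is bounded.)

Uhlenbeck \cite{U1} proved that points are removable. Tao--Tian \cite{TT} and
Smith--Uhlenbeck \cite{SU} treated closed sets of codimension four in higher
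dimensions, and \cite[Appendix C]{SU} constructs gauges across sets of
codimension three under stronger curvature bounds. Instantons of fractional
charge with a singular surface go back to Forg\'acs--Horv\'ath--Palla
\cite{FHP}. Sibner--Sibner \cite{SS} showed that along a smooth surface a
finite energy connection is asymptotic to a flat one, whose holonomy is the
only obstruction to removal. This picture underlies the gauge theory of
Kronheimer--Mrowka for surfaces and foams \cite{KM1,KM2}. It cannot hold for
general sets of finite area, since near the sets of Theorem \ref{main} all flat
connections are locally trivial. To our knowledge no non-removable set
satisfying (1) and (2) was known.

The proof rests on one observation. If an instanton has holonomy around a
surface, then a hole can be opened in the surface at an arbitrarily small cost
in energy and area, \emph{however large the holonomy is} (Lemma \ref{hole}).
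The rim of the hole lies on a new singular torus, whose holonomy anticommutes
with the direction of the old one. This is the mechanism of the Alice strings
of physics \cite{Schwarz}. We then open holes in the new surfaces, and continue
until every small loop is contractible. The gluings are obstructed. We cancel
the obstructions by the method of Taubes \cite{Taubes}, with the standard
instanton replaced by an unobstructed singular instanton of very small charge
(Lemma \ref{balance}). The analysis follows Donaldson--Sullivan \cite{DS} and
Donaldson--Kronheimer \cite[Section 7.2]{DK}. Infinite gluing of smooth
instantons was developed in \cite{Tsukamoto gluing}.

\section{Preliminaries: Singular instantons}

We use two results of Uhlenbeck \cite{U2}, valid over a ball of dimension at
most four with a nearly Euclidean metric.
\begin{itemize}
\item[(U1)] A smooth connection with $\norm{F}_2$ small has a smooth connection
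matrix $a$ with $d^*a=0$ and $\norm{a}_{W^{1,2}}\le C\norm{F}_2$.
\item[(U2)] A weak Yang--Mills connection $a$ which is small in $W^{1,2}$ and
satisfies $d^*a=0$ is smooth in the interior.
\end{itemize}
We allow connection matrices in $L^4_{loc}$ with curvature in $L^2_{loc}$, and
gauge transformations in $W^{1,4}_{loc}$. An ASD connection of this class is
smooth in suitable gauges. To see this, mollify its matrix. The matrices
converge in $L^4$ and their curvatures in $L^2$. Apply (U1) on small balls,
take a weak limit, and apply (U2). Gauge transformations between smooth
matrices are automatically smooth.

We shall meet measurable conformal structures at bounded distance from smooth
ones. The $L^4$-norm of $1$-forms and the $L^2$-norm of $2$-forms then change
by bounded factors only. On a closed oriented $4$-manifold $Y$, each class in
$H^2(Y;\R)$ still has a unique closed representative of least $L^2$-norm, and
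this is coclosed. The star operator therefore splits $H^2(Y;\R)$ into subspaces
$H^\pm$, on which the intersection form is positive and negative definite.
The following lemma is of the kind used in \cite{DS}.

\begin{lemma}\label{hodge}
Let $Y$ be $\R^4$, or a closed manifold with $b^+=0$, with such a conformal
structure. Then $d^+$ has a bounded right inverse from self-dual $L^2$-forms to
$1$-forms $v$ with $v\in L^4$ and $\nabla v\in L^2$.
\end{lemma}

\begin{proof}
The forms $dv$ make up a closed subspace of $L^2$, on which $d$ has a bounded
right inverse. Since $\int dv\wedge dv=0$, we have
$\norm{dv}_2^2=2\norm{d^+v}_2^2$. So $d^+$ has closed range. A self-dual form
$G$ orthogonal to the range is closed. Hence $\norm{G}_2^2=\int G\wedge G\le0$.
\end{proof}

\begin{definition}\label{singular}
A \emph{singular instanton} $(P,A)$ over $X$ consists of a compact set $P$ with
$\Hm^2(P)<\infty$ and an instanton $A$ over $X\setminus P$, subject to two
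conditions.

(S1) Outside a closed $\Hm^2$-null subset, $P$ is a smoothly embedded surface.
We call the points of this surface \emph{regular}.

(S2) Every point of $X$ has a neighborhood $U$ such that $A=A^\flat+a$ on
$U\setminus P$, with $A^\flat$ flat and $a\in L^4(U)$. Moreover there are a
finite group $\Gamma\subset SO(4)$ and a map $\pi:B^4\to U$ inducing a
homeomorphism $B^4/\Gamma\to U$, with $\Hm^2(\pi^{-1}P)<\infty$. Over
$U\setminus P$ the map $\pi$ is an oriented smooth covering, $d\pi$ and its
inverse are bounded, and $\pi^*\ad A^\flat$ has trivial holonomy.
\end{definition}

At a regular point, the holonomy of $A^\flat$ around a meridian of $P$ has
finite order. So near this point $A^\flat$ is gauge equivalent to
$i\alpha\,d\theta$ for some rational $\alpha>0$, where $\theta$ is the angle
around $P$. We say that the point has \emph{type} $\alpha$.

Let $W_A$ be the Banach space of $\ad$-valued $1$-forms $u$ on $X\setminus P$
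with $u\in L^4$ and $d_Au\in L^2$. Let $L^2_+$ be the space of self-dual
$\ad$-valued $L^2$-forms. Write $H_A\subset L^2_+$ for the orthogonal
complement of $d_A^+W_A$, and $\Pi_A$ for the orthogonal projection onto $H_A$.

\begin{lemma}\label{fredholm}
For a singular instanton, $H_A$ is finite dimensional, and there is a bounded
operator $R_A:L^2_+\to W_A$ with $d_A^+R_A+\Pi_A=1$. A nonzero element of $H_A$
is smooth on $X\setminus P$ and vanishes on no nonempty open set.
\end{lemma}

\begin{proof}
Let $\eta\in L^2_+$ be supported in a fixed compact subset of a set $U$ as in
(S2). Pull it back to $B^4$, and trivialize the adjoint bundle by
$A^\flat$-parallel sections. The group $\Gamma$ acts on these by a constant
representation. Extend the pulled back conformal structure to $\R^4$ by the
Euclidean one. Solve $d^+v=\pi^*\eta$ by Lemma \ref{hodge} and average over
$\Gamma$, so that $v$ descends to $U\setminus P$. If $\chi$ is a cut-off
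function in $U$ equal to $1$ on the compact set, then $\chi v\in W_A$ and
\[ d_A^+(\chi v)=\eta+(d\chi\wedge v+\chi[a\wedge v])^+ .\]
Multiplication by an $L^4$-function is compact from $W^{1,2}(B^4)$ to $L^2$.
A partition of unity thus gives a bounded operator $S:L^2_+\to W_A$ with
$d_A^+S-1$ compact. So the range of $d_A^+$ is closed and of finite
codimension. We get $R_A$ by composing $S$ with a generalized inverse of
$d_A^+S$ and adding an operator of finite rank.

Elements of $H_A$ satisfy $d_A^+d_A^*G=0$ on the connected set $X\setminus P$.
This equation is of Laplace type, so regularity and unique continuation apply.
\end{proof}

\section{Preliminaries: Two models over $S^4$}

Both models come from the following construction. Let $p:Y\to S^4$ be a double
cover branched along a smooth surface $\Sigma$, with involution $\tau$. We
arrange that $p$ has the form $(r,\theta)\mapsto(r,2\theta)$ in polar
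coordinates normal to $\Sigma$. The round metric then induces a measurable
conformal structure on $Y$ at bounded distance from a smooth one.

Let $L_k\subset Y$ be finitely many closed oriented surfaces, pairwise
transverse and without triple points. Assume that $\tau$ preserves each $L_k$
and reverses its orientation. We also write $L_k$ for the Poincar\'e dual
class. Set $P:=\Sigma\cup\bigcup p(L_k)$. Assume that the monodromy
$\pi_1(S^4\setminus P)\to\Z/2$ of $p$ lifts to $\Z/4=\{\pm1,\pm j\}$, and let
$J$ be the resulting flat $SU(2)$-connection. Since $jij^{-1}=-i$, a real form
$a$ on $Y$ with $\tau^*a=-a$ defines an $\ad$-valued form $ia$ on
$S^4\setminus P$.

Take a complex line bundle with a section vanishing transversally on $L_k$,
and write a unitary connection in the frame given by this section. Taking the
anti-invariant part of the connection form, we obtain a real $1$-form $b_k$ on
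$Y\setminus L_k$ with $\tau^*b_k=-b_k$ and
$|b_k|\le C/\mathrm{dist}(\cdot,L_k)$. Locally along $L_k$, it is the sum of a
smooth form and a closed form of period $2\pi$. The form $db_k$ extends
smoothly over $Y$ and represents $-2\pi L_k$.

Suppose that $t_k\in\mathbb{Q}$ and $\sum t_kL_k\in H^-$. Then there is an
anti-invariant $c\in W^{1,2}$ such that $a:=\sum t_kb_k+c$ has ASD
differential. The connection $A:=J+ia$ has curvature $i\,da$. So it is an
instanton, and
\begin{equation}\label{charge}
 \kappa(A)=-\frac12\Big(\sum t_kL_k\Big)^2 .
\end{equation}

The pair $(P,A)$ is a singular instanton. Condition (S1) is clear. For (S2),
choose complex valued coordinates $(w_1,w_2)$ at a point of $Y$ in which the
$L_k$ through this point are coordinate lines. If $\tau$ fixes the point, it
acts on the tangent and normal planes of these $L_k$ by reflections. So by
averaging we can also arrange that $\tau$ is complex conjugation. Let $N$ be a
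common denominator of the $t_k$. Apply $w\mapsto w^N/|w|^{N-1}$ in each
coordinate defining one of the $L_k$, and compose with $p$ to get $\pi$. For
$A^\flat$ take $J$ plus the closed parts of the forms $it_kb_k$.

The first model opens a hole.

\begin{lemma}\label{hole}
Let $\alpha>0$ be rational and let $\delta>0$. There is a singular instanton
$(P,M)$ over $S^4$ with $\kappa(M)<\delta$ and with a regular point $x$ of type
$\alpha$, such that $P$ is a piece of a round $2$-sphere near $x$ and the
meridian at $x$ is contractible in $S^4\setminus P$.
\end{lemma}

\begin{proof}
Write $S^4=\C^2\cup\{\infty\}$. For $0<s<1/4$ put
\begin{gather*}
 \Sigma:=\{|z_1|=1,\ |z_2|=s\},\\
 D_1:=\{z_1=1,\ |z_2|\le s\},\qquad D_2:=\{|z_1|\le1,\ z_2=s\}.
\end{gather*}
The torus $\Sigma$ is unknotted, so $\pi_1(S^4\setminus\Sigma)=\Z$. Hence $J$
exists and $Y$ is simply connected. The Euler characteristic of $Y$ is $4$, so
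$b_2(Y)=2$.

The discs $D_k$ leave $\Sigma$ radially, in orthogonal normal directions. Their
preimages $L_k$ are smooth spheres meeting transversally in one point. Rotating
$z_k$ preserves $\Sigma$ and moves $D_k$ off itself. With suitable orientations
we therefore have $L_1^2=L_2^2=0$ and $L_1\cdot L_2=1$. It follows that
\[ H^\pm=\R\,(L_1\pm qL_2)\]
for some $q=q(s)>0$, and that $q$ is the least value of $\norm{e}_2^2$ over
closed forms $e$ representing $L_1$. The configurations for nearby values of
$s$ differ by diffeomorphisms $C^1$-close to the identity, so $q$ is
continuous.

We claim that $q(s)\le Cs$. Let $\chi$ be $0$ within distance $2s$ of the
circle $\{|z_1|=1,\ z_2=0\}$ and $1$ beyond distance $3s$, with
$|d\chi|\le C/s$. The closed form $d\chi\wedge d\arg z_1$ has squared norm at
most $Cs^{-2}s^3$. Its support misses the solid torus
$\{|z_1|=1,\ |z_2|\le s\}$, outside which $p$ is a trivial covering. Lift the
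form to one sheet and extend it by zero. The lift has integral $0$ over $L_1$
and $\pm2\pi$ over $L_2$. So it represents $\pm2\pi L_1$, which proves the
claim.

Thus $q$ takes arbitrarily small rational values. Apply the construction to
the class $\alpha L_1-\alpha qL_2$. By (\ref{charge}) the charge is
$\alpha^2q$. The center $x=(1,0)$ of $D_1$ has type $\alpha$. The sphere
$\{z_2=0\}\cup\{\infty\}$ meets $P$ only at $x$, and transversally. Deleting a
small disc from it gives a contraction of the meridian.
\end{proof}

The second model is used to cancel obstructions.

\begin{lemma}\label{balance}
For each rational $t>0$ there is a singular instanton $E_t$ over $S^4$ with
$\kappa(E_t)=t^2/2$. If $t$ is small, then $H_{E_t}=0$.
\end{lemma}

\begin{proof}
The quotient of $\C P^2$ by complex conjugation is diffeomorphic to $S^4$
\cite{Kuiper,Massey}. We take $Y=\overline{\C P}{}^2$, so that $H^+=0$, and
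$L_k=\{x_k=0\}$ for $k=0,1,2$. The complement of $\Sigma\cup p(L_0)$ is
$(\C^2\setminus\R^2)/\tau$, which is homotopy equivalent to a circle. So $J$
exists. Choose
\[ (t_0,t_1,t_2)=(0,\ \tfrac15+t,\ -\tfrac15).\]
The charge is $t^2/2$ by (\ref{charge}). We can take $E_t=E_0+t\,i(b_1+c)$,
where $E_0$ is flat and $c\in W^{1,2}$ does not depend on $t$.

Compose $p$ with the map $[x_k]\mapsto[x_k^5/|x_k|^4]$ of $Y$ to itself. This
gives a branched covering $\overline{\C P}{}^2\to S^4$ with group
$(\Z/5)^2\rtimes\Z/2$, whose differential and its inverse are bounded off $P$.
It trivializes $\ad E_0$. Lemma \ref{hodge} and averaging give a right inverse
$R$ of $d^+_{E_0}$ which is bounded into $W^{1,2}$ of the cover.

Let $v$ be the component of $R\eta$ orthogonal to $i$, regarded as a complex
valued $1$-form on the cover. The deck transformation
$x_1\mapsto e^{2\pi i/5}x_1$ multiplies $v$ by $e^{\pm4\pi i/5}$. In affine
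coordinates along $L_1$, it therefore multiplies each coefficient of $v$ by
$e^{2\pi im/5}$ for some $m\in\{\pm1,\pm2,\pm3\}$. So the coefficients have
mean zero on the circles around $L_1$. Wirtinger's inequality on these circles
gives
\[ \norm{v/\mathrm{dist}(\cdot,L_1)}_2\le C\norm{v}_{W^{1,2}} .\]
Consequently $\norm{[i(b_1+c)\wedge R\eta]}_2\le C\norm{\eta}_2$. Hence $R$
maps into $W_{E_t}$, and $d^+_{E_t}R=1+O(t)$ is invertible for small $t$.
\end{proof}

\section{Gluing with a small loss of energy}

Let $(P,B)$ and $(P',M)$ be singular instantons over $X$ and $S^4$. We say that
$x\in X$ and $x'\in S^4$ \emph{match} in either of the following cases.
\begin{itemize}
\item[(a)] $x\notin P$ and $x'\notin P'$.
\item[(b)] Both are regular points of type $\alpha$, and $P'$ is a piece of a
round $2$-sphere near $x'$.
\end{itemize}

\begin{proposition}\label{gluing}
Suppose that $x$ and $x'$ match. Let $O$ be an open neighborhood of $x$ and let
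$\delta>0$. There is a singular instanton $(Q,A)$ over $X$ such that:
\begin{itemize}
\item[(i)] The singular sets and bundles of $A$ and $B$ agree outside a compact
subset of $O$, and $\Hm^2(Q)<\Hm^2(P)+\delta$.
\item[(ii)] $\norm{A-B}_{L^4(X\setminus O)}+
\norm{F_A-F_B}_{L^2(X\setminus O)}<\delta$.
\item[(iii)] $|\kappa(A)-\kappa(B)-\kappa(M)|<\delta$ and
$\norm{|F_A|^2-|F_B|^2}_1<4\pi^2\kappa(M)+\delta$.
\end{itemize}
In case (b), suppose that the meridian at $x'$ is contractible in
$S^4\setminus P'$. Let $\Delta$ be an embedded disc which meets $P$ only at
$x$, transversally, and whose boundary misses $O$. Then we can also arrange:
\begin{itemize}
\item[(iv)] $\partial\Delta$ is contractible in $(\Delta\cup O)\setminus Q$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1. Auxiliary instantons.}
Set $H:=H_B\oplus H_M$. By Lemma \ref{balance}, fix a non-flat $E$ with $H_E=0$
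and $8\pi^2\kappa(E)\dim H<\delta/2$. Choose an oriented conformal coordinate
$y\in\R^4\cup\{\infty\}$ such that $E$ is smooth on
$\{|y|\ge1\}\cup\{\infty\}$ and $F_E(\infty)\ne0$. In the radial gauge centered
at $\infty$, its matrix is
\begin{equation}\label{tail}
 a'=\frac{\iota_y\omega}{2|y|^4}+O(|y|^{-4}),\qquad \nabla a'=O(|y|^{-4}).
\end{equation}
Here $\iota_y$ is contraction with the position vector, and $\omega\ne0$ is the
constant form whose coefficients are those of $F_E(\infty)$ in the coordinate
$y/|y|^2$. Inversion reverses orientation, so
$\omega\in\Lambda^+\otimes su(2)$.

Choose nonempty open sets $\Omega_B\subset O\setminus(P\cup\{x\})$ and
$\Omega_M\subset S^4\setminus(P'\cup\{x'\})$. For (iv), we choose them disjoint
from $\Delta$ and from a fixed smooth contraction of the meridian at $x'$. A
point $z\in\Omega_B\sqcup\Omega_M$, together with a choice $\rho$ of oriented
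orthonormal frame and fiber trivialization at $z$, defines $v(z,\rho)\in H$ by
\[ \ip{v(z,\rho)}{G}=\ip{\rho\,\omega}{G(z)}\qquad(G\in H).\]
These vectors span $H$, by Lemma \ref{fredholm} and because
$SO(4)\times SU(2)$ acts irreducibly on $\Lambda^+\otimes su(2)$. Their average
over $\rho$ is zero. Hence $0$ is an interior point of their convex hull. By
Steinitz's theorem the same is true for some $m\le2\dim H$ of them,
$v_k=v(z_k,\rho_k)$. After a perturbation the $z_k$ are distinct. The $v_k$
span $H$ and satisfy a linear relation with positive coefficients. So there are
affine functions $m_k$, positive on the closed unit ball of $H$, with
\begin{equation}\label{weights}
 \sum_k m_k(h)\,v_k=h .
\end{equation}
(If $H=0$, take $m=0$ and omit Step 4.)

\emph{Step 2. An approximate solution.}
We use one rule for all connected sums. Suppose that the outer connection is
$\Theta+a$ on a coordinate ball $\{|y|<r\}$, and that the inner one is
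$\Theta+a'$ on $\{|y|>1\}\subset\R^4$, with the same flat $\Theta$. Let
$a'_\ell$ be the pull-back of $a'$ by $y\mapsto y/\ell$. Fix a smooth $\chi$
with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. To \emph{attach at
scale} $\ell$, put the rescaled inner connection on $\{|y|\le\ell\}$, and use
\[ \Theta+\chi(|y|/\ell)\,a+\big(1-\chi(2|y|/r)\big)a'_\ell
   \qquad(\ell<|y|<r).\]

Let $|h|\le1$ and let $\mu>0$ be small. Attach a copy of $E$ at each $z_k$ at
scale $\mu_k:=\mu\sqrt{m_k(h)}$. Here $\Theta=0$, and we use the normal
coordinates and radial gauge determined by $\rho_k$.

Next attach $M$ to $B$ at scale $\lambda$. We use an oriented chart at $x$
whose differential at $x$ is an isometry, and an oriented conformal coordinate
on $S^4$ with $x'=\infty$. In case (a), $\Theta=0$. In case (b), we choose the
coordinates so that $P$ near $0$ and $P'$ on $\{|y|>1\}$ coincide with one
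plane through $0$, and $\Theta=i\alpha\,d\theta$. By (S2) we have
$a,a'\in L^4$ and $d_\Theta a,d_\Theta a'\in L^2$. We call this the main neck.
All the gluing neighborhoods are fixed and mutually disjoint, and those in $X$
have closure in $O$.

Denote the resulting connection over $X$ by $A_0$ and its singular set by $Q$.
We call $B$, $M$ and the copies of $E$ the \emph{pieces}. We write $o_\lambda$
for a quantity which tends to $0$ with $\lambda$ for fixed $\mu$, uniformly in
$h$. Only finitely many such quantities occur, and we always take $\lambda$ so
small that they are at most $\mu^3$. The symbols $O(\cdot)$ and $o(\cdot)$
refer to $\mu\to0$ and are uniform in $h$.

The main neck contributes $o_\lambda$ to $\norm{F^+_{A_0}}_2$. Indeed, the
differentials of the two cut-off functions are bounded in $L^4$. The norms of
$a$ and $d_\Theta a$ on $\{|y|<2\lambda\}$ tend to zero, as do those of
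$a'_\lambda$ and $d_\Theta a'_\lambda$ on $\{|y|>r/2\}$. Splitting the neck at
$|y|=\sqrt\lambda$ shows that $\norm{\,|a|\,|a'_\lambda|\,}_2\to0$. Finally,
the rescaled conformal structure of $X$ tends to that of $S^4$.

Near $z_k$ we have $|a|\le C|y|$, and the metric is Euclidean up to
$O(|y|^2)$. Apart from $o_\lambda$, the ball $\{|y|\le\mu_k\}$ contributes
$O(\mu^2)$ to $\norm{F^+_{A_0}}_2$, and on $\{\mu_k<|y|<r\}$ formula
(\ref{tail}) gives $|F^+_{A_0}|\le C\mu^2/|y|^2$. Thus
\begin{equation}\label{error}
 \norm{F^+_{A_0}}_2\le C\mu^2|\log\mu|^{1/2}\le C\mu^{7/4}.
\end{equation}

\emph{Step 3. Solving modulo $H$.}
Cut each neck of scale $\ell$ along $|y|=\ell^{1/2}$. This divides $X$ into
parts $X_T$, one for each piece $T$. Choose logarithmic cut-off functions
$\beta_T$, equal to $1$ on $X_T$, with $\norm{d\beta_T}_4=o(1)$. In a neck, the
function of the outer piece is supported in $\{|y|>\ell^{3/4}\}$, and that of
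the inner piece in $\{|y|<\ell^{1/4}\}$. On the support of $\beta_T$, the
bundles and singular sets of $A_0$ and $T$ agree, and $\norm{A_0-T}_4=o(1)$.
The conformal structures there differ by $o(1)$ uniformly, and we identify
their self-dual forms by projection.

For $\eta\in L^2_+$, let $\eta_T$ be its restriction to $X_T$, extended by zero
over the piece. Using Lemma \ref{fredholm}, put
\[ R_0\eta:=\sum_T\beta_TR_T\eta_T,\qquad
   \Pi_0\eta:=(\Pi_B\eta_B,\Pi_M\eta_M)\in H,\]
and put $Ig:=\beta_Bg_B+\beta_Mg_M$ for $g\in H$. Since $H_E=0$, H\"older's
inequality gives $d^+_{A_0}R_0+I\Pi_0=1+o(1)$ in operator norm. Composing with
the inverse of this operator, we get uniformly bounded operators
$R:L^2_+\to W_{A_0}$ and $\Pi:L^2_+\to H$ with $d^+_{A_0}R+I\Pi=1$.

By (\ref{error}) and the contraction principle, the equation
\[ \eta+(R\eta\wedge R\eta)^+=-F^+_{A_0}\]
has a unique small solution. With $u:=R\eta$ and $g:=\Pi\eta$ we have
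\begin{equation}\label{extended}
 F^+_{A_0}+d^+_{A_0}u+(u\wedge u)^+=-Ig,\qquad
 \norm{u}_{W_{A_0}}+|g|\le C\mu^{7/4}.
\end{equation}

The vector $g$ depends continuously on $h$. To see this, identify the data for
different $h$ by diffeomorphisms which dilate the auxiliary pieces and depend
smoothly on $h$. Then $A_0$ varies continuously in $L^4$, and $F_{A_0}$ in
$L^2$. The operators above are strongly continuous and uniformly bounded. So
the fixed point of our uniform contraction is continuous.

\emph{Step 4. Cancelling the obstruction.}
Let $T$ be $B$ or $M$, and let $G\in H_T$ have norm one. Put $s:=\mu^{1/2}$.
Let $\psi$ be equal to $\chi(|y|/s)$ near each $z_k\in\Omega_T$, to $\beta_T$
in the main neck, and to $1$ on the rest of the piece. We pair (\ref{extended})
with $\psi G$. We may use the metric of the piece, at a cost $o_\lambda$.

The right side gives $-\ip{g}{G}+o(1)|g|$, and the quadratic term gives
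$O(\mu^{7/2})$. Since $\psi u\in W_T$, we have $\ip{d_T(\psi u)}{G}=0$. Near
$z_k$ the form $G$ is bounded, so the $L^{4/3}$-norm of $|d\psi|\,|G|$ is
$O(s^2)+o_\lambda$. On the support of $\psi$, the $L^4$-norm of $A_0-T$ is
$O(\mu^2/s^2)+o_\lambda$. Therefore
\[ \ip{d_{A_0}u}{\psi G}=O(\mu)\norm{u}_4=O(\mu^{11/4}).\]

It remains to compute $\ip{F_{A_0}}{\psi G}$. Near $z_k$, on $\{|y|\ge s\}$, we
have $A_0=T+w$, where $w$ is the cut-off of $a'_{\mu_k}$. The curvature $F_T$
is ASD and contributes nothing. The term $w\wedge w$ contributes
$O(\mu^4/s^2)=O(\mu^3)$. Since $\psi w\in W_T$, formula (\ref{tail}) gives
\begin{align*}
 \ip{d_Tw}{\psi G}&=-\ip{d\psi\wedge w}{G}\\
 &=-\frac{\pi^2}{2}\mu_k^2\ip{\rho_k\omega}{G(z_k)}+O(\mu^2s+\mu^3/s).
\end{align*}
Here we used the identity
\[ \int_{\R^4}\Big(d\chi(|y|/s)\wedge\frac{\iota_y\omega}{2|y|^4}\Big)\,d^4y
   =\frac{\pi^2}{2}\,\omega,\]
which follows from $\int_{S^3}y_ay_b=\frac{\pi^2}{2}\delta_{ab}$. Summing over
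$k$ and using (\ref{weights}), we obtain
\[ g(h)=\frac{\pi^2}{2}\mu^2\big(h+o(1)\big)\qquad(|h|\le1).\]
By Brouwer's theorem, $g(h)=0$ for some $h$ when $\mu$ is small. For this $h$,
the connection $A:=A_0+u$ is ASD.

\emph{Step 5. Conclusion.}
Near each point, $Q$ is a diffeomorphic image of part of the singular set of a
piece, and $A$ differs from that piece by an $L^4$-form. So $(Q,A)$ is a
singular instanton. The new parts of $Q$ are rescaled copies of fixed sets of
finite area, which gives (i). On each $X_T$ we have $\norm{F_A-F_T}_2=o(1)$,
and the energy of $T$ outside $X_T$ is $o(1)$. Together with (\ref{extended})
and the choice of $E$, this gives (ii) and (iii).

For (iv), note that the auxiliary singular sets miss both $\Delta$ and the
chosen contraction in $S^4\setminus P'$. Along $\Delta$, the loop
$\partial\Delta$ is homotopic to a meridian of the plane in the main neck. This
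meridian is contractible in the rescaled copy of $S^4\setminus P'$ by a
homotopy which lies in $O$ and misses $Q$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Fix a countable basis of $X$ consisting of coordinate balls, and a countable
dense set of smooth embedded loops in each ball. List the resulting pairs
(ball, loop) as $(U_n,\gamma_n)$, $n\ge1$, so that each pair occurs infinitely
often.

Let $A_0$ be the product connection, let $P_0=\emptyset$, and let $N_0$ be a
closed ball in the given open set. We construct singular instantons $(P_n,A_n)$
and compact sets $N_n\subset N_{n-1}$, with nonempty interior containing $P_n$,
such that for $n\ge1$:
\begin{itemize}
\item[(A)] $\Hm^2(P_n)<\varepsilon$ and $\Hm^2_{1/n}(N_n)<\varepsilon$, where
$\Hm^2_{1/n}$ is defined by coverings by sets of diameter at most $1/n$.
\item[(B)] $\kappa-1/n<\kappa(A_n)<\kappa$.
\item[(C)] $\norm{A_n-A_{n-1}}_4+\norm{F_{A_n}-F_{A_{n-1}}}_2<2^{-n}$ over
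$X\setminus N_{n-1}$.
\item[(D)] $\norm{|F_{A_n}|^2-|F_{A_{n-1}}|^2}_1
 <4\pi^2\big(\kappa(A_n)-\kappa(A_{n-1})\big)+2^{-n}$.
\item[(E)] If $\gamma_n$ misses $N_{n-1}$, then it is contractible in
$U_n\setminus N_n$.
\end{itemize}

Suppose that stage $n-1$ is complete and that $\gamma_n$ misses $N_{n-1}$. Span
$\gamma_n$ by an immersed disc in $U_n$ with finitely many double points.
Almost every small translate of this disc misses the $\Hm^2$-null set of
non-regular points of $P_{n-1}$. Almost every one is also transverse to the
regular part and has no double point on it. Take such a translate, so small
that its boundary stays in $U_n\setminus N_{n-1}$ during the translation. It
meets $P_{n-1}$ in finitely many points. Surround them by balls with disjoint
closures in $U_n\cap\mathrm{int}\,N_{n-1}$, each meeting only one sheet of the
disc.

In each ball in turn, apply Proposition \ref{gluing} with the model of Lemma
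\ref{hole} of the matching type. We take the charges of the models and the
numbers $\delta$ so small that the total charge stays below $\kappa$. By (iv),
$\gamma_n$ now has a contraction in $U_n$ which misses the singular set. We may
take it smooth, so that its image $Z$ is compact and nowhere dense. If
$\gamma_n$ meets $N_{n-1}$, skip these operations and put $Z=\emptyset$.

Next apply case (a) of Proposition \ref{gluing} in a ball in
$\mathrm{int}\,N_{n-1}\setminus Z$, with $M=E_t$. The charges $t^2/2$ are dense
in $(0,\infty)$, so we can achieve (B). This defines $(P_n,A_n)$. If all the
numbers $\delta$ are small enough, then (C), (D) and $\Hm^2(P_n)<\varepsilon$
hold. Finally, cover $P_n$ by open sets showing that
$\Hm^2_{1/n}(P_n)<\varepsilon$. Let $N_n$ be a compact neighborhood of $P_n$
contained in their union and in $N_{n-1}\setminus Z$. Then (A) and (E) hold.

Set $K:=\bigcap_nN_n$. By (A), $\Hm^2(K)\le\varepsilon$, which is (1).

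Every compact subset of $X\setminus K$ misses some $N_n$. By (C), the $A_n$
converge in $L^4_{loc}(X\setminus K)$, and their curvatures converge in
$L^2_{loc}$. The limit $A$ is ASD, hence smooth in suitable gauges. By (B) and
(D), the densities $|F_{A_n}|^2$ converge in $L^1(X)$. Their limit equals
$|F_A|^2$ almost everywhere, since $K$ has volume zero. So
$\kappa(A)=\lim\kappa(A_n)=\kappa$, which is (3).

A closed set of finite $\Hm^2$-measure is nowhere dense and does not disconnect
any connected open subset of $X$. Let $U$ be a ball of our basis. Every loop in
$U\setminus K$ is freely homotopic there to a listed loop, and this loop misses
$N_{n-1}$ for all large $n$. By (E) it is contractible in $U\setminus K$. Thus
$U\setminus K$ is simply connected.

Now let $V$ be connected and open. Consider a based loop in $V$, or a disc in
$V$ whose boundary misses $K$. Subdivide its domain finely and move the
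vertices off $K$. Then replace the edges, and after them the triangles, inside
small sets $U\setminus K$ with $U\subset V$ in the basis. This gives a
uniformly close map into $V\setminus K$ with the same base point or boundary.
Hence $\pi_1(V\setminus K)\to\pi_1(V)$ is surjective and injective, which is
(2). \qed

\section{Proof of Theorem \ref{removable}}

We keep the connection on the $2$-skeleton of a fine grid and fill in the cells
which meet $K$. The use of a generic grid comes from the approximation theory
of Sobolev maps. It was applied to connections by Petrache--Rivi\`ere
\cite{PR}.

\begin{lemma}\label{fill}
Let $k=3$ or $4$. Suppose that a smooth connection is given near the boundary
of the unit $k$-cube, and that its restriction to the boundary has sufficiently
small energy $e=\int|F|^2$. For every $\delta>0$, there is a smooth connection
over the cube which agrees with it on a smaller neighborhood of the boundary
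and has energy at most $Ce+\delta$.
\end{lemma}

\begin{proof}
Shrink the cube slightly and round its corners. The boundary $S$ of the result
has energy arbitrarily close to $e$. Radial projection identifies $S$ with
$S^{k-1}$ by a uniformly bi-Lipschitz diffeomorphism. Apply (U1) on two
overlapping balls covering $S^{k-1}$. The transition function is within
$C\norm{F}_2$ of a constant in $W^{2,2}\subset C^0$. So the gauges patch to a
global smooth matrix $a$ with $\norm{a}_{W^{1,2}}\le C\norm{F}_{L^2(S)}$.
Inside $S$, use $a$ multiplied by a radial cut-off function. Its energy is at
most $C(\norm{a}_{W^{1,2}}^2+\norm{a}_4^4)$. Join it to the given connection in
radial gauge, by reparametrizing the radial variable in a thin collar. The
added energy tends to zero with the width of the collar.
\end{proof}

Let $A$ be a finite energy Yang--Mills connection over $X\setminus K$. Work in
a coordinate ball where its energy $e$ is small, and let $U$ be a smaller
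concentric ball. Consider the translates of the cubical grid of small mesh $h$,
keeping the cubes which meet $\overline U$. The projections of $K$ to the
coordinate $2$-planes are null sets. So for almost every translate the
$2$-skeleton misses $K$. By Fubini's theorem we can choose such a translate
with
\[ \sum_{k=2}^4\ \sum_{\dim\sigma=k}h^{4-k}\int_{\sigma\setminus K}|F_A|^2
   \le Ce,\]
where $\sigma$ runs over the cells.

Apply Lemma \ref{fill}, after rescaling, to each $3$-cell meeting $K$. Extend
the result smoothly to a neighborhood of that cell, keeping $A$ near the
$2$-skeleton. Then apply the lemma to each $4$-cell meeting $K$. The displayed
bound gives the smallness required on every cell, and it bounds the total
energy. We obtain a smooth connection $A_h$ over $U$, of energy at most $Ce+h$,
which equals $A$ at distance greater than $2h$ from $K$.

Put $A_h$ in the gauge (U1), and let $a$ be a weak $W^{1,2}$-limit of the
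matrices as $h\to0$. The gauge transformations relating them to $A$ are bounded
in $W^{1,4}_{loc}(U\setminus K)$. Hence $a$ is gauge equivalent to $A$ over
$U\setminus K$, and is a weak Yang--Mills connection there. Since $K$ has
capacity zero, we can multiply test forms by the functions $\chi_n$ and pass to
the limit. So $a$ is a weak Yang--Mills connection over all of $U$. By (U2) it
is smooth.

The transition function between two such local extensions is smooth off $K$ and
has locally bounded derivative. It is therefore locally Lipschitz across $K$,
and then smooth. So the local extensions define a smooth bundle and connection
over $X$. \qed

\end{document}
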